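# Sharp remainder terms in the Sobolev and isoperimetric inequalities with monomial and homogeneous weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, the deficit in the sharp Sobolev inequality with monomial weights of Cabré and Ros-Oton, for every $1<p<D$. This gives gradient stability with the optimal exponent $\max\{2,p\}$ and a constant depending only on $D$ and $p$. The two-sided estimate extends to every norm, every convex cone, and every homogeneous weight satisfying the concavity condition of Cabré, Ros-Oton and Serra. In the same generality we prove the sharp strong-form quantitative isoperimetric inequality. Its unweighted case gives the exponent conjectured by Neumayer for arbitrary surface tensions.

## 1. Results

### 1.1. Monomial weights

Let $n\ge2$, $A_i\ge0$, $x^A=\prod|x_i|^{A_i}$, $D=n+\sum A_i$, and $\mathbb R^n_*=\{x: x_i>0\text{ whenever }A_i>0\}$. For $1<p<D$ put $p_*=pD/(D-p)$ and $q=p/(p-1)$. Cabré and Ros-Oton [CR] found the best constant $S_A$ in
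$$S_A\|u\|_{p_*}^p\le\|\nabla u\|_p^p ,$$
where the norms refer to $x^Adx$ on $\mathbb R^n_*$. Here $u$ belongs to $\dot W^{1,p}$, the closure of the restrictions of $C^1_c(\mathbb R^n)$ functions under $\|u\|_{p_*}+\|\nabla u\|_p$. Equality holds for
$$v=\pm(a+b|x-z|^q)^{1-D/p},\qquad a,b>0,\quad z_i=0\text{ whenever }A_i>0 .$$
Let $\mathcal M_u$ be the set of these $v$ with $\|v\|_{p_*}=\|u\|_{p_*}$.

**Theorem 1.** *For $0\ne u\in\dot W^{1,p}$ put*
$$\mathcal R(u)=\inf_{v\in\mathcal M_u}\int_{\mathbb R^n_*}(|\nabla u|+|\nabla v|)^{p-2}\,|\nabla u-\nabla v|^2\,x^Adx .$$
*There are $c,C>0$, depending only on $D$ and $p$, such that*
$$c\,\mathcal R(u)\le\|\nabla u\|_p^p-S_A\|u\|_{p_*}^p\le C\,\mathcal R(u). \tag{1.1}$$
*Consequently*
$$1-\frac{S_A\|u\|_{p_*}^p}{\|\nabla u\|_p^p}\ \ge\ c\inf_{v\in\mathcal M_u}\left(\frac{\|\nabla u-\nabla v\|_p}{\|\nabla u\|_p}\right)^{\max\{2,p\}}. \tag{1.2}$$
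*The exponent in (1.2) is optimal for every $A$ and $p$.*

### 1.2. General cones, weights and norms

Let $\Sigma\subseteq\mathbb R^n$ be an open convex cone and $L=\overline\Sigma\cap(-\overline\Sigma)$. Let $w:\Sigma\to(0,\infty)$ be homogeneous of degree $\alpha\ge0$, with $w^{1/\alpha}$ concave ($w$ constant if $\alpha=0$). Put $D=n+\alpha$ and $\mu=w\mathbf 1_\Sigma\,dx$. A positive concave function on a line is constant, so $\mu$ is invariant under translations in $L$.

Let $K$ be a bounded open convex set containing $0$, with gauge $\|\cdot\|$ and support function $H$. Fix $\Lambda$ with $B_{1/\Lambda}\subset K\subset B_\Lambda$. We multiply $w$ by a constant so that $\mu(K)=1$.

For $E\subset\Sigma$ of locally finite perimeter in $\Sigma$, with outer normal $\mathbf n$, put
$$P(E)=\int_{\Sigma\cap\partial^*E}H(\mathbf n)\,w\,d\mathcal H^{n-1},\qquad \operatorname{def}(E)=P(E)-D\mu(E)^{1-1/D}.$$
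The isoperimetric inequality of [CR, CRS] says that $\operatorname{def}(E)\ge0$.

**Theorem 2.** *There is $C=C(D,\Sigma,\Lambda)$ such that, if $P(E)<\infty$ and $\mu(E)=R^D\in(0,\infty)$, then*
$$\inf_{z\in L}\left\{\int_{\Sigma\cap\partial^*E}\Big(H(\mathbf n)-\mathbf n\cdot\frac{x-z}{\|x-z\|}\Big)w\,d\mathcal H^{n-1}+\frac{\mu\big(E\,\triangle\,(z+RK)\big)^2}{R^{D+1}}\right\}\le C\operatorname{def}(E).$$

The boundary integral is always at least $\operatorname{def}(E)$, by (2.2) below. So this estimate is also two-sided.

For functions we assume $K=-K$, so that $H$ is an arbitrary norm. Let $d\nu=Dr^{D-1}dr$ on $(0,\infty)$, and set
$$U(r)=(a_0+b_0r^q)^{-D/p_*},\qquad U_\lambda(r)=\lambda^{D/p_*}U(\lambda r),\qquad S=\int|U'|^pd\nu .$$
Here $b_0=(p-1)/(D-p)$, and $a_0>0$ is chosen so that $\int U^{p_*}d\nu=1$. Let
$$\mathcal M=\{\pm U_\lambda(\|x-z\|):\lambda>0,\ z\in L\}.$$
Write $t^{\langle s\rangle}=|t|^s\operatorname{sgn}t$. For $u\in\dot W^{1,p}(\mu)$ with $\|u\|_{p_*}=1$, put
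$$\delta(u)=\int H(\nabla u)^pd\mu-S,\qquad d(u,v)=\big\|u^{\langle p_*/2\rangle}-v^{\langle p_*/2\rangle}\big\|_{L^2(\mu)} .$$
For $v=\pm U_\lambda(\|x-z\|)$, the field
$$X_v=\mp|U_\lambda'(\|x-z\|)|^{p-1}\frac{x-z}{\|x-z\|}$$
is a.e. a subgradient of $H^p/p$ at $\nabla v$. Hence the Bregman divergence
$$\mathcal B(u,v)=\int\Big[H(\nabla u)^p-H(\nabla v)^p-pX_v\cdot(\nabla u-\nabla v)\Big]d\mu$$
has a nonnegative integrand.

**Theorem 3.** *Let $K=-K$ and $1<p<D$. There is $C=C(D,p,\Sigma,\Lambda)$ such that every $u\in\dot W^{1,p}(\mu)$ with $\|u\|_{p_*}=1$ satisfies*
$$\inf_{v\in\mathcal M}d(u,v)^2\le C\delta(u), \tag{1.3}$$
$$\delta(u)\le\inf_{v\in\mathcal M}\mathcal B(u,v)\le C\delta(u). \tag{1.4}$$

No smoothness or strict convexity of $H$ is assumed, and the constants depend on $w$ only through its degree. If $\Sigma=\mathbb R^n$ and $K=-K$, both theorems are invariant under linear changes of variables. By John's theorem the constants are then independent of the norm.

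### 1.3. Previous results and what is new

*Sharp inequalities.* The isoperimetric inequality of [CR] was extended to the setting of §1.2 in [CRS]. For the corresponding sharp Sobolev inequalities and their extremals, see [Ng, CFR, BGK].

*Stability for functions.* For the Euclidean norm on $\mathbb R^n$ without weight, (1.2) is due to Bianchi and Egnell [BE] when $p=2$. For all $p$ it is due to Figalli and Zhang [FZ], after non-sharp results including [CFMP, N2]. The optimal dependence on $n$ was found in [DEFFL] for $p=2$ and by Zhou and Zou [ZZ] for all $p$. For $p=2$, Seuffert [Se] treated a monomial weight with one nonzero exponent, and Ciraolo, Pacella and Polvara [CPP] treated unweighted cones. For general norms, sharp stability is known at $p=1$ [FMP2].

*Stability for sets.* The sharp bound for the symmetric difference is due to Figalli, Maggi and Pratelli [FMP1] for the Wulff inequality, and to Figalli and Indrei [FI] in cones. Cinti, Glaudo, Pratelli, Ros-Oton and Serra [CGPRS] proved it for the weights above and Euclidean perimeter.

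The stronger bound for the boundary integral was known in unweighted settings:

- for Euclidean perimeter, in $\mathbb R^n$ [FJ] and in convex cones [CaPP];
- for smooth elliptic and planar crystalline $H$ [N1];
- for crystalline norms in every dimension [DM].

For general $H$, Neumayer [N1] bounded the normalized boundary integral raised to the power $2n/(n+1)$, and conjectured that the power $1$ is correct.

*New here.* To my knowledge, the following are new.

1. Sharp Sobolev stability for all monomial weights and all $1<p<D$, and more generally for all the cones and weights of §1.2.
2. Sharp Sobolev stability for arbitrary norms and $p>1$, even on $\mathbb R^n$ without weight.
3. The strong form of the theorem of [CGPRS], for every $K$ and uniformly in the weight. The case $\Sigma=\mathbb R^n$ gives Neumayer's conjectured exponent for every surface tension.

I do not track the growth of the constants in $D$, so the dimensional bounds of [DEFFL, ZZ] are not recovered.

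### 1.4. Method and conventions

Theorem 2 follows the transport and trace strategy of [FMP1, FI, CGPRS]. We apply the trace inequality only to bounded functions, which removes the need to modify $E$. One test function then locates the centre.

For Theorem 3, we apply Theorem 2 to level sets and find that the rays from a suitable centre carry nearly equal mass. On most rays, $u$ is then close to a one-dimensional extremal, by a quantitative form of the transport argument of [CNV] (compare [CFMP]). Finally we show that the scales of these extremals agree. The passage from (1.3) to gradient estimates is in the spirit of [N2]. No spectral analysis or concentration-compactness is used.

Constants $c,C$, and those implicit in $\asymp$, depend only on $D,p,\Sigma,\Lambda$. By homogeneity there is a probability measure $\sigma$ on $\Sigma\cap\partial K$ with
$$\int F\,d\mu=\iint F(r\theta)\,d\nu(r)\,d\sigma(\theta).$$
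For $s>1$, $s'=s/(s-1)$, $\xi\in\mathbb R$ and $\eta\ge0$,
$$\mathcal Y_s(\xi,\eta):=\frac{|\xi|^s}{s}+\frac{\eta^{s'}}{s'}-\xi\eta\ \asymp_s\ \big(\xi^{\langle s/2\rangle}-\eta^{s'/2}\big)^2. \tag{1.5}$$
Indeed, by homogeneity we may take $\eta=1$. Both sides then vanish only at $\xi=1$, to exactly second order, and both grow like $|\xi|^s$. In particular, for $0<\kappa<1$ the convex function $\Theta_\kappa(m)=1-\kappa+\kappa m-m^\kappa$ satisfies
$$\Theta_\kappa(m)=\mathcal Y_{1/\kappa}(m^\kappa,1)\asymp_\kappa(\sqrt m-1)^2\qquad(m\ge0). \tag{1.6}$$
We also use
$$m^\kappa+(1-m)^\kappa\ge1+(2^{1-\kappa}-1)m\qquad(0\le m\le\tfrac12). \tag{1.7}$$

## 2. Proof of Theorem 2

Write $r=\|x\|$, $\operatorname{div}_wX=\operatorname{div}X+X\cdot\nabla\log w$, and $\oint F=\int_{\Sigma\cap\partial^*E}Fw\,d\mathcal H^{n-1}$. Let $P_E$ be the measure $G\mapsto\oint\mathbf 1_GH(\mathbf n)$. By homogeneity,
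$$\operatorname{div}_w\big(\psi(r)x/r\big)=\psi'(r)+(D-1)\psi(r)/r .$$
If $\alpha>0$, the concave $1$-homogeneous function $h=w^{1/\alpha}$ satisfies $h(y)\le\nabla h(x)\cdot y$. Thus, for a.e. $x\in\Sigma$ and all $y\in\Sigma$,
$$y\cdot\nabla\log w(x)\ge\max\Big\{0,\ \alpha+\log\frac{w(y)}{w(x)}\Big\}. \tag{2.1}$$
This is trivial for $\alpha=0$.

**Lemma 4.** *Suppose $\mu(E)+P(E)<\infty$.*

(a) *Let $X=\phi(x)x$, where $\phi$ is locally Lipschitz off the origin and $|x|(|\phi|+|x\cdot\nabla\phi|)$ is bounded. Then $\int_E\operatorname{div}_wX\,d\mu=\oint X\cdot\mathbf n$.*

(b) *If $T:\mathbb R^n\to\overline\Sigma$ is bounded and Lipschitz, then*
$$N(T):=\oint T\cdot\mathbf n-\int_E\operatorname{div}_wT\,d\mu\in[0,\infty).$$

*Proof.* Let $\chi(t)=\min\{1,(t-1)_+\}$, $d_\Sigma=\operatorname{dist}(\cdot,\partial\Sigma)$, and $\chi_k=\chi(kd_\Sigma)\,(1-\chi(|x|/k))$. If $\Sigma=\mathbb R^n$, use $d_\Sigma=|x|$ in (a) and omit the first factor in (b). Apply the Gauss–Green formula to $w\chi_kX$ and $w\chi_kT$.

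In (a), $x\cdot\nabla\chi_k$ is uniformly bounded and tends to zero a.e. Since $1/|x|\in L^1(E,\mu)$, dominated convergence applies.

In (b), $d_\Sigma$ is nondecreasing in the directions of $\overline\Sigma$, so $T\cdot\nabla\chi_k\ge-\sup|T|/k$. By (2.1), $\operatorname{div}_wT$ is bounded below, and Fatou's lemma applies. ∎

By scaling, assume $\mu(E)=1$. Since $(D-1)\int_Kr^{-1}d\mu=D$, part (a) gives
$$\oint\Big(H(\mathbf n)-\mathbf n\cdot\frac xr\Big)=P(E)-(D-1)\int_E\frac{d\mu}r=\operatorname{def}(E)+(D-1)\int_{E\triangle K}\Big|\frac1r-1\Big|\,d\mu. \tag{2.2}$$
For $E=K\cap\Sigma$ the left side vanishes, so dilates of $K\cap\Sigma$ have zero deficit.

### Step 1. A smooth approximate transport

By [M1, M2] there is a convex $\varphi$ such that $T_0=\nabla\varphi$ pushes $\mu|_E$ to $\mu|_K$, and
$$w(x)=w(T_0(x))\det\nabla^2\varphi(x)\quad\text{for a.e. }x\in E.$$
Here $\nabla^2\varphi$ is the absolutely continuous part of the Hessian. The target is convex and bounded, so we may take $\varphi$ finite on $\mathbb R^n$ with $T_0\in\overline{K\cap\Sigma}$ a.e.

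Let $\lambda_i$ be the eigenvalues of $\nabla^2\varphi$, let $\Phi(s)=\min\{s,s^2\}$, and use the operator norm on matrices. By (2.1), a.e. in $E$,
$$\operatorname{tr}\nabla^2\varphi+T_0\cdot\nabla\log w-D\ \ge\ \sum_i(\lambda_i-1-\log\lambda_i)\ \ge\ \tfrac14\Phi(|\nabla^2\varphi-I|).$$

The mollifications $T_\varepsilon$ of $T_0$ are smooth and Lipschitz, take values in $\overline{K\cap\Sigma}$, and satisfy $\nabla T_\varepsilon\ge0$. Also $(T_\varepsilon,\nabla T_\varepsilon)\to(T_0,\nabla^2\varphi)$ a.e. Therefore
$$Z_\varepsilon=\operatorname{div}_wT_\varepsilon-D-\tfrac14\Phi(|\nabla T_\varepsilon-I|)$$
is at least $-D-1$ and has a nonnegative limit a.e. in $E$. Hence $\int_E(Z_\varepsilon)_-d\mu\to0$. Now
$$\operatorname{def}(E)=\oint\big(H(\mathbf n)-T_\varepsilon\cdot\mathbf n\big)+N(T_\varepsilon)+\int_E(\operatorname{div}_wT_\varepsilon-D)\,d\mu,$$
and $T_\varepsilon\cdot\mathbf n\le\|T_\varepsilon\|H(\mathbf n)$. This recovers the isoperimetric inequality $\operatorname{def}\ge0$, which we use below.

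Fix any $\delta>\operatorname{def}(E)$. It suffices to bound the infimum in Theorem 2 by $C\delta$. By (2.2) the infimum is at most $D+\delta+4$, so we may assume $\delta$ is small. For $T=T_\varepsilon$ with $\varepsilon$ small enough,
$$\int(1-\|T\|)\,dP_E+N(T)+\int_E\Big(|\operatorname{div}_wT-D|+\Phi(|\nabla T-I|)+|T-T_0|\Big)d\mu\le C\delta. \tag{2.3}$$

### Step 2. A trace inequality for bounded functions

Let $g:\mathbb R^n\to[0,1]$ be Lipschitz, with $\mu(E\cap\{g>0\})\le\frac12$. We claim that
$$\int_Eg\,d\mu+\int g\,dP_E\le C\int_E|\nabla g|\,d\mu+C\delta. \tag{2.4}$$

Put $G_t=\{g>t\}$, $m_t=\mu(E\cap G_t)$ and $\beta_t=\int_{E^{(1)}\cap\{g=t\}}w\,d\mathcal H^{n-1}$, where $E^{(1)}$ is the set of density points of $E$. For a.e. $t\in(0,1)$, the formulas for intersections of sets of finite perimeter [Ma, Theorem 16.3] give
$$P(E\cap G_t)\le P_E(G_t)+C\beta_t,\qquad P(E\setminus G_t)\le P(E)-P_E(G_t)+C\beta_t .$$
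Add these, and use the isoperimetric inequality and (1.7) with $\kappa=1-1/D$. This gives $m_t\le C(\delta+\beta_t)$.

The second inequality, together with $P(E\setminus G_t)\ge D(1-m_t)$, gives $P_E(G_t)\le\delta+Dm_t+C\beta_t$. Integrating both bounds over $t\in(0,1)$ and using the coarea formula proves (2.4).

Let $a_i$ be a median of $T_i-x_i$ with respect to $\mu|_E$. Apply (2.4) to the $2n$ functions $g=\min\{1,(\pm(T_i-x_i-a_i))_+\}^2$. For every $\eta>0$,
$$|\nabla g|\le2\sqrt g\,|\nabla T-I|\le\eta g+(2+\eta^{-1})\Phi(|\nabla T-I|).$$
Absorbing $\eta g$ and using (2.3), we obtain
$$\int_E\min\{1,|T-x-a|^2\}\,d\mu+\int\min\{1,|T-x-a|^2\}\,dP_E\le C\delta. \tag{2.5}$$
With the first term of (2.3), this yields
$$\int\min\{1,(\|x+a\|-1)^2\}\,dP_E\le C\delta. \tag{2.6}$$
Translating $E$ and the maps along $L$, we may assume $a\perp L$.

### Step 3. The bound $|a|\le C\sqrt\delta$

Suppose $a\neq0$. The dual cone of $\Sigma$ spans $L^\perp$. So for one choice of $e=\pm a/|a|$ there is a unit vector $\xi$ with $\xi\cdot e\ge c$ and $\xi\cdot x\ge0$ on $\Sigma$. Put $t(x)=\xi\cdot x/(\xi\cdot e)$, $\eta=1/(6\Lambda)$, and
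$$\phi(x)=\left(1-\frac{(t(x)+\eta/2)^2+|x-t(x)e|^2}{\eta^2}\right)_+^3 .$$
Then $0\le\phi\le1$, $\operatorname{supp}\phi\subset\frac12K$ and $\|\phi\|_{C^2}\le C$. Moreover $\partial_e\phi\le0$ on $\Sigma$, and $\partial_e\phi\le-c$ on $cK$. Since $\mu(cK)=c^D$,
$$\Big|\,a\cdot\int_K\nabla\phi\,d\mu\Big|\ge c|a|. \tag{2.7}$$

Let $\phi_a(x)=\phi(x+a)$. Lemma 4 gives
$$\int_E\nabla\phi_a\cdot(T-x)\,d\mu=\oint\phi_a(T-x)\cdot\mathbf n-N(\phi_aT)-\int_E\phi_a(\operatorname{div}_wT-D)\,d\mu .$$
We have $0\le N(\phi_aT)\le N(T)$, because $N((1-\phi_a)T)\ge0$. On $\operatorname{supp}\phi_a$ we have $|T-x-a|\le C$, and $P_E(\operatorname{supp}\phi_a)\le C\delta$ by (2.6). Thus the right side has absolute value at most $C(1+|a|)\delta$.

On the other hand, pointwise,
$$|\nabla\phi_a\cdot(T-x)-\nabla\phi(T_0)\cdot a|\le C(1+|a|)\big(\min\{1,|T-x-a|\}+|T-T_0|\big).$$
Also $\int_E\nabla\phi(T_0)\,d\mu=\int_K\nabla\phi\,d\mu$. By (2.3), (2.5) and (2.7), $c|a|\le C(1+|a|)\sqrt\delta$. As $\delta$ is small, $|a|\le C\sqrt\delta$.

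Hence (2.5) and (2.6) hold with $a=0$. Since $\|T\|\le1$, we conclude that
$$\mu(E\setminus2K)+\int\min\{1,(r-1)^2\}\,dP_E\le C\delta. \tag{2.8}$$

### Step 4. Conclusion

Consider the fields
$$X_0=\Big(1-\frac1r\Big)_+^2\frac xr,\qquad X_1=\frac{(1-r)_+^2\,x}{\max\{r,1/2\}^{D}},\qquad X_2=(1-r)_+^2\frac xr .$$
Each is bounded by $C\min\{1,(r-1)^2\}$. By Lemma 4(a) and (2.8), $|\int_E\operatorname{div}_wX_j\,d\mu|\le C\delta$.

Since $\operatorname{div}_wX_0\ge2r^{-2}(1-1/r)_+$ and $\mu(E\setminus 2K)\le C\delta$,
$$\int_{E\setminus K}(1-1/r)\,d\mu\le C\delta. \tag{2.9}$$
Let $F=(K\cap\Sigma)\setminus E$. Splitting $E\setminus K$ at $r=1+\sqrt\delta$ gives
$$\mu(F)=\mu(E\setminus K)\le C\sqrt\delta. \tag{2.10}$$

The set $G=\frac12K\cap\Sigma$ has zero deficit, and
$$P(G\cap E)+P(G\setminus E)\le P(G)+CP_E(\tfrac12\overline K)\le P(G)+C\delta .$$
The isoperimetric inequality and (1.7) give $\min\{\mu(G\cap E),\mu(G\cap F)\}\le C\delta$. By (2.10) the second measure is the smaller one, so $\mu(G\cap F)\le C\delta$.

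For $j=1,2$ we have $\int_K\operatorname{div}_wX_j\,d\mu=0$, so $|\int_F\operatorname{div}_wX_j\,d\mu|\le C\delta$. The function $\operatorname{div}_wX_1$ is bounded for $r<\frac12$ and equals $-2(1-r)r^{1-D}$ for $\frac12<r<1$. Hence $\int_F(1-r)\,d\mu\le C\delta$. For $r<1$,
$$\operatorname{div}_wX_2=(D-1)(1/r-1)-(D+1)(1-r).$$
Hence $\int_F(1/r-1)\,d\mu\le C\delta$. Together with (2.2), (2.9) and (2.10), this proves Theorem 2. ∎

## 3. The one-dimensional inequality

Put $\gamma=1+p_*/q=p_*(1-1/D)$. Direct differentiation gives
$$|U_\lambda'|^p=(\lambda r)^qU_\lambda^{p_*},\qquad r^{1-D}\big(r^{D-1}|U_\lambda'|^{p-1}\big)'=Da_0U_\lambda^{p_*-1}. \tag{3.1}$$
Testing the second identity with $U_\lambda$ gives $Da_0=S$. So for Lipschitz $f$ with bounded support in $[0,\infty)$,
$$\int(-f')\,|U_\lambda'|^{p-1}d\nu=S\int fU_\lambda^{p_*-1}d\nu. \tag{3.2}$$
Let $d_\nu$ be the distance $d$ with $\nu$ in place of $\mu$.

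**Lemma 5.** *Let $f\ge0$ be Lipschitz on $[0,\infty)$, with bounded support and $\int f^{p_*}d\nu=1$.*

(a) *Suppose $\{f>0\}=[0,R)$, and define $\tau_f$ on $[0,R)$ by $\int_0^{\tau_f(r)}U^{p_*}d\nu=\int_0^rf^{p_*}d\nu$. Then $\int_0^R(-f')f^{\gamma-1}\tau_f\,d\nu\ge S$.*

(b) *In general, $\inf_\lambda d_\nu(f,U_\lambda)^2\le C\big(\int|f'|^pd\nu-S\big)$.*

*Proof.* In (b) we may also assume $\{f>0\}=[0,R)$: add $\eta(R-r)_+$ with $R$ large, normalize, and let $\eta\to0$.

*An identity.* For $m\in(0,1)$ let $r(m)$ and $\tau(m)$ be the $m$-quantiles of $f^{p_*}\nu$ and $U^{p_*}\nu$. Put $G(s)=s^DU(s)^{p_*}$, and define functions of $m$ by
$$y=r^Df(r)^{p_*},\qquad Y=G(\tau),\qquad \zeta=y/Y,\qquad V=-f'(r)f(r)^{-p_*/p}.$$
Then $\int_0^1|V|^pdm=\int|f'|^pd\nu$ and $\int_0^1\tau^qdm=S$. Differentiating in $m$ gives
$$(\log r)'=\frac1{Dy},\qquad(\log\tau)'=\frac1{DY},\qquad \gamma V=(D-1)y^{-1/D}-D\big(y^{1-1/D}\big)'. \tag{3.3}$$

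Multiply the last identity by $\tau$ and integrate by parts. The boundary term $\tau y^{1-1/D}=\tau r^{D-1}f(r)^\gamma$ vanishes at $m=0$. Since $\tau r^{D-1}$ is increasing, this term is at most $\frac\gamma D\int_m^1|V|\tau$, so it also vanishes at $m=1$. Using $\tau Y^{-1/D}=a_0+b_0\tau^q$, we find
$$\gamma\int_0^1V\tau\,dm=\int_0^1(a_0+b_0\tau^q)\big(D+\Psi(\zeta)\big)\,dm,$$
where
$$\Psi(\zeta)=(D-1)\zeta^{-1/D}+\zeta^{1-1/D}-D\ge c\min\{1,(\zeta-1)^2\}.$$
The same computation applies to $U$, for which $\zeta=1$ and $V=\tau^{q-1}$. Subtracting the two identities gives
$$\int_0^1V\tau\,dm=S+\frac1\gamma\int_0^1(a_0+b_0\tau^q)\Psi(\zeta)\,dm .$$
This proves (a). It also gives
$$\frac1p\Big(\int|f'|^pd\nu-S\Big)=\int_0^1\mathcal Y_p(V,\tau)\,dm+\frac1\gamma\int_0^1(a_0+b_0\tau^q)\Psi(\zeta)\,dm\ \ge0. \tag{3.4}$$
Fix $\delta>\int|f'|^pd\nu-S$. Since $d_\nu^2\le2$, we may assume $\delta$ is small.

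*A lower bound for $\zeta$.* Let $\bar m=\min\{m,1-m\}$. We have $m\asymp\tau^D$ for $m\le\frac12$, and $1-m\asymp\tau^{-D(q-1)}$ for $m\ge\frac12$. Therefore
$$Y\asymp\bar m,\qquad\tau^{q-1}\le C\bar m^{-1/D}.$$
We claim that $\zeta\ge c$ on $I=[M\delta,1-M\delta]$, for a suitable constant $M$.

Fix $m\in I$ and $J=[m-\eta\bar m,m]$, with $0<\eta\le\frac12$. By (3.4), the set $\{\zeta<\frac12\}$ has measure at most $C\delta$. If $M\eta$ is large, there is therefore $m_1\in J$ with $y(m_1)\ge c_1\bar m$, where $c_1$ does not depend on $\eta$ or $M$.

By (1.5), $|V|\le C(1+\tau^{q-1}+\mathcal Y_p(V,\tau))$. Hence
$$\int_J|V|\le C(\eta+M^{-1})\,\bar m^{1-1/D}.$$
By (3.3), $(y^{1-1/D})'\ge-\gamma|V|/D$. So
$$y(m)^{1-1/D}\ge\big(c_1^{1-1/D}-C(\eta+M^{-1})\big)\bar m^{1-1/D}.$$
Choosing $\eta$ small and then $M$ large proves the claim. It follows that $\int_I(1/\zeta-1)^2dm\le C\delta$.

*Conclusion.* Replacing $f$ by $\lambda^{D/p_*}f(\lambda\,\cdot)$ does not change $y$ or $V$. We may thus assume that $h=\log(r/\tau)$ vanishes at $m=\frac12$. By (3.3), $h'=(1/\zeta-1)/(DY)$, so $\int_I\bar m^2h'^2\le C\delta$.

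Cauchy–Schwarz gives $h^2\le C\delta/\bar m\le C$ on $I$. Integrating by parts on each half of $I$ gives $\int_Ih^2\le2\int_I\bar m|hh'|$, and hence $\int_Ih^2\le C\delta$.

The function $\log G(s)$ is Lipschitz in $\log s$, and $h$ and $1/\zeta$ are bounded on $I$. Therefore
$$\int_{r(I)}\big(f^{p_*/2}-U^{p_*/2}\big)^2d\nu=\int_I\Big(1-\sqrt{\frac{G(r)}{\zeta\,G(\tau)}}\Big)^2dm\le C\int_I\big(h^2+(1/\zeta-1)^2\big)dm\le C\delta .$$
The complement of $r(I)$ has $f^{p_*}\nu$-measure $2M\delta$. Its $U^{p_*}\nu$-measure is at most $C\delta$, because $r\asymp\tau$ at the endpoints of $I$ and both tails of $U^{p_*}\nu$ behave like powers. This proves (b). ∎

## 4. Proof of Theorem 3

Until §4.4, assume that $u\ge0$ is Lipschitz with compact support, that $\|u\|_{p_*}=1$, and that $\mu\{u=t\}=0$ for every $t>0$. Put $E_t=\Sigma\cap\{u>t\}$. Define the nonincreasing function $\rho:(0,\infty)\to[0,\infty)$ by
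$$\int_0^{\rho(t)}U^{p_*}d\nu=\int_{E_t}u^{p_*}d\mu. \tag{4.1}$$
Products of a positive power of $u$ with a power of $\rho(u)$ are understood to be zero where $u=0$.

### 4.1. The deficit controls the level sets

**Lemma 6.**
$$\int\mathcal Y_p\big(H(\nabla u),u^{\gamma-1}\rho(u)\big)\,d\mu+\int_0^\infty t^{\gamma-1}\rho(t)\operatorname{def}(E_t)\,dt\le\frac{\delta(u)}p .$$

*Proof.* The function $R(t)=\mu(E_t)^{1/D}$ is continuous and nonincreasing on $[0,\sup_\Sigma u]$. By the coarea formula and the isoperimetric inequality, for $s<t$,
$$\|H(\nabla u)\|_\infty\big(R(s)^D-R(t)^D\big)\ge\int_s^tDR^{D-1}.$$
So $-R'\ge1/\|H(\nabla u)\|_\infty$ a.e. The inverse $f$ of $R$, extended by zero, is therefore Lipschitz. It is equimeasurable with $u$, and $\rho(f(r))=\tau_f(r)$. Hence $\int u^{p_*}\rho(u)^qd\mu=S$.

By the coarea formula, the first term in the lemma thus equals
$$\frac{\delta(u)}p+S-\int_0^\infty t^{\gamma-1}\rho(t)P(E_t)\,dt .$$
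After the substitution $t=f(r)$, Lemma 5(a) reads $\int_0^\infty t^{\gamma-1}\rho(t)\,DR(t)^{D-1}dt\ge S$. The lemma follows. ∎

### 4.2. Rays carry nearly equal mass

**Lemma 7.** *After a translation of $u$ along $L$, the function $m(\theta)=\int u(r\theta)^{p_*}d\nu(r)$ satisfies*
$$\int(\sqrt m-1)^2d\sigma\le C\delta(u).$$

*Proof.* *Case $L=\{0\}$.* Let $\ell_t(\theta)=\nu\{r:r\theta\in E_t\}$ and $\kappa=1-1/D$. Then $\int\ell_t\,d\sigma=\mu(E_t)$. Since $1/r$ is decreasing,
$$(D-1)\int_{E_t}\frac{d\mu}{\|x\|}\le D\int\ell_t^\kappa\,d\sigma .$$
For a.e. $t<\sup_\Sigma u$, the isoperimetric inequality, the first identity in (2.2), and Theorem 2 give
$$D\mu(E_t)^\kappa\int\Theta_\kappa\Big(\frac{\ell_t}{\mu(E_t)}\Big)d\sigma\le P(E_t)-(D-1)\int_{E_t}\frac{d\mu}{\|x\|}\le C\operatorname{def}(E_t).$$

The function $m$ is the average of $\ell_t/\mu(E_t)$ against the probability measure $p_*t^{p_*-1}\mu(E_t)\,dt$. By Jensen's inequality,
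$$\int\Theta_\kappa(m)\,d\sigma\le C\int_0^\infty t^{p_*-1}\mu(E_t)^{1/D}\operatorname{def}(E_t)\,dt .$$
By (4.1), $t^{p_*}\mu(E_t)\le U(0)^{p_*}\rho(t)^D$. Hence
$$t^{p_*-1}\mu(E_t)^{1/D}\le Ct^{\gamma-1}\rho(t).$$
Lemma 6 and (1.6) finish this case.

*Case $k=\dim L\ge1$.* Fix the vertices $e_0,\dots,e_k$ of a regular simplex in $L$ centred at $0$. Put
$$\Sigma_j=\{x\in\Sigma:e_j\cdot x>e_i\cdot x\text{ for all }i\ne j\},\qquad\omega_j=\mu(K\cap\Sigma_j)>0.$$
These open convex cones partition $\Sigma$ up to a null set, and their closures contain no lines. Consider the $C^1$ function on $L$
$$z\mapsto\int\max_j\,e_j\cdot(x-z)\;u^{p_*}d\mu+\sum_j\omega_j\,e_j\cdot z .$$
It is coercive, because $\sum_j\omega_je_j\cdot z>\min_je_j\cdot z$ for $z\neq0$. At a minimum point,
$$\sum_j\Big(\omega_j-\int_{z+\Sigma_j}u^{p_*}d\mu\Big)e_j=0 .$$
The coefficients sum to zero, so by affine independence they all vanish. Translate $u$ so that $z=0$.

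On $\Sigma_j$ with the weight $w/\omega_j$, the set $K$ has measure one and $u$ has norm one. The number $S$ depends only on $D$ and $p$, so the corresponding deficits satisfy $\sum_j\omega_j\delta_j(u)=\delta(u)$. The angular measure of $\Sigma_j$ is $\sigma|_{\Sigma_j}/\omega_j$. Apply the first case to each $\Sigma_j$, multiply by $\omega_j$, and sum. ∎

### 4.3. Matching the scales

Translate $u$ as in Lemma 7, and fix $\delta>\delta(u)$. Since $d^2\le4$, we may assume $\delta$ is small. Put $f_\theta(r)=u(r\theta)$ and $g_\theta(r)=H(\nabla u(r\theta))$. Discarding a $\sigma$-null set of $\theta$, we have $|f_\theta'|\le g_\theta$ a.e. Define $\varepsilon(\theta)>0$ by
$$\varepsilon(\theta)^2=\delta+\Big(\int g_\theta^p\,d\nu-Sm(\theta)^{p/p_*}\Big)+\big(\sqrt{m(\theta)}-1\big)^2+\int\mathcal Y_p\big(g_\theta,f_\theta^{\gamma-1}\rho(f_\theta)\big)d\nu .$$
The second term is nonnegative by Lemma 5(b). Since $\int m\,d\sigma=1$, its integral is $\delta(u)+S\int\Theta_{p/p_*}(m)\,d\sigma$. Lemmas 6 and 7 therefore give
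$$\int\varepsilon^2d\sigma\le C\delta. \tag{4.2}$$
Call $\theta$ *good* if $\varepsilon(\theta)\le\varepsilon_0$, where $\varepsilon_0\le\frac12$ is a small constant.

*One good ray.* Fix a good $\theta$ and drop it from the notation. Lemma 5(b), applied to $m^{-1/p_*}f$, gives $\lambda=\lambda(\theta)$ with $d_\nu(f,U_\lambda)\le C\varepsilon$. By (3.2) and $g\ge-f'$,
$$\int\mathcal Y_p\big(g,|U_\lambda'|^{p-1}\big)d\nu\le\frac1p\int g^pd\nu+\frac Sq-S\int fU_\lambda^{p_*-1}d\nu .$$
Concavity of $m^{p/p_*}$ and (1.5) give
$$\frac1p\int g^pd\nu\le\frac Sp+S\,\frac{m-1}{p_*}+\frac{\varepsilon^2}p,\qquad\int fU_\lambda^{p_*-1}d\nu\ge1+\frac{m-1}{p_*}-C\varepsilon^2 .$$
The terms linear in $m-1$ cancel, so $\int\mathcal Y_p(g,|U_\lambda'|^{p-1})\,d\nu\le C\varepsilon^2$. By (1.5) and (3.1), the function
$$\mathcal E=\big|f^{p_*/2}-U_\lambda^{p_*/2}\big|+\big|g^{p/2}-U_\lambda^{p_*/2}(\lambda r)^{q/2}\big|+\big|g^{p/2}-f^{p_*/2}\rho(f)^{q/2}\big|$$
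satisfies $\|\mathcal E\|_{L^2(\nu)}\le C\varepsilon$. We claim that
$$\int_2^4\min\big\{1,\ |\rho(\lambda^{D/p_*}U(s))-s|\big\}\,ds\le C\varepsilon. \tag{4.3}$$

To prove this we may take $\lambda=1$, after replacing $f,g,\rho$ by
$$\lambda^{-D/p_*}f(\cdot/\lambda),\qquad\lambda^{-D/p}g(\cdot/\lambda),\qquad\rho(\lambda^{D/p_*}\,\cdot).$$
Put $k(t)=\min\{1,|\rho(t)-U^{-1}(t)|\}$ on $[U(4),U(2)]$, and $k=0$ elsewhere. If $r\in[1,5]$ and $f(r)\in[U(4),U(2)]$, then
$$|U^{-1}(f(r))-r|+|\rho(f(r))^{q/2}-r^{q/2}|\le C\mathcal E(r).$$
Thus $k(f)\le\min\{1,C\mathcal E\}$ on $[1,5]$. Also $|f'|\le1+g^p\le C(1+\mathcal E^2)$ there.

If $\varepsilon_0$ is small, then $f>U(2)$ somewhere in $[1,2]$, and $f<U(4)$ somewhere in $[4,5]$. Therefore
$$\int k(t)\,dt\le\int_1^5k(f)|f'|\,dr\le C\int_1^5(\mathcal E+\mathcal E^2)\,dr\le C\varepsilon .$$
Substituting $t=U(s)$ proves (4.3).

*Two good rays.* The function $\rho$ is the same on all rays, and this forces the scales to agree. Let $\theta,\theta'$ be good, with scales $\lambda\le\lambda'$, and put $b=c\min\{1,\log(\lambda'/\lambda)\}$. The function $\log U$ is Lipschitz on $[2,4]$. So for $c\le1$ small enough,
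$$\lambda'^{D/p_*}U(s+b)\ge\lambda^{D/p_*}U(s)\qquad(2\le s\le3).$$
As $\rho$ is nonincreasing,
$$b\le\big[s+b-\rho(\lambda'^{D/p_*}U(s+b))\big]+\big[\rho(\lambda^{D/p_*}U(s))-s\big].$$
Since $b\le1$, this remains true when each bracket is replaced by the minimum of its absolute value and $1$. Integrating over $[2,3]$ and using (4.3) gives $b\le C(\varepsilon(\theta)+\varepsilon(\theta'))$.

Finally, $|\lambda\partial_\lambda U_\lambda^{p_*/2}|\le CU_\lambda^{p_*/2}$ implies $d_\nu(U_\lambda,U_{\lambda'})\le Cb$. Hence
$$d_\nu(U_{\lambda(\theta)},U_{\lambda(\theta')})\le C\big(\varepsilon(\theta)+\varepsilon(\theta')\big). \tag{4.4}$$

*All rays.* By (4.2) there is $\theta_0$ with $\varepsilon(\theta_0)^2\le C\delta$. It is good because $\delta$ is small. Put $\lambda_0=\lambda(\theta_0)$. For good $\theta$, (4.4) gives
$$d_\nu(f_\theta,U_{\lambda_0})^2\le C\big(\varepsilon(\theta)^2+\delta\big).$$
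For all other $\theta$,
$$d_\nu(f_\theta,U_{\lambda_0})^2\le m(\theta)+1\le C\varepsilon(\theta)^2 .$$
Integrating in $\theta$ and letting $\delta\downarrow\delta(u)$ proves (1.3) under our standing assumptions.

### 4.4. General functions

Let $u\ge0$ be Lipschitz with compact support. If $ue^{sx_1}$ takes some positive value on a set of positive measure, then $\partial_1u/u=-s$ on a subset of $\{u>0\}$ of positive measure. This happens for at most countably many $s$. Normalizing and letting $s\to0$ through the other values gives (1.3) for $u$.

Now let $u$ be Lipschitz with compact support and change sign. Put $m_\pm=\int u_\pm^{p_*}d\mu$, $\tilde u_\pm=u_\pm/\|u_\pm\|_{p_*}$ and $\kappa=p/p_*$. Replacing $u$ by $-u$ if necessary, assume $m_-\le\frac12$. Then
$$\delta(u)=m_+^\kappa\delta(\tilde u_+)+m_-^\kappa\delta(\tilde u_-)+S(m_+^\kappa+m_-^\kappa-1).$$
By (1.7), $\delta(\tilde u_+)+m_-\le C\delta(u)$. Since $d(u,\tilde u_+)^2\le2m_-$, (1.3) follows for $u$. It extends to $\dot W^{1,p}(\mu)$ by density.

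For (1.4), take $v\in\mathcal M$. By symmetry we may assume $v>0$. Integrating (3.2) over the rays from the centre of $v$, and using density, gives
$$\int X_v\cdot\nabla u\,d\mu=S\int v^{p_*-1}u\,d\mu .$$
Since $X_v\cdot\nabla v=H(\nabla v)^p$ has integral $S$,
$$\mathcal B(u,v)=\delta(u)+pS\Big(1-\int v^{p_*-1}u\,d\mu\Big)=\delta(u)+pS\int\mathcal Y_{p_*}(u,v^{p_*-1})\,d\mu .$$
By (1.5) the last integral is comparable to $d(u,v)^2$. So (1.4) follows from (1.3). ∎

## 5. Proof of Theorem 1

Take $\Sigma=\mathbb R^n_*$, $K=B_1$, and $w$ a multiple of $x^A$. If $\alpha=\sum A_i>0$, then $w^{1/\alpha}$ is a multiple of a weighted geometric mean, hence concave. The assertions are invariant under multiplying $w$ or $u$ by a positive constant. For fixed $D$ there are only finitely many cones $\mathbb R^n_*$, so the constant in Theorem 3 depends only on $D$ and $p$.

Inequality (1.1) now follows from (1.4) and the standard pointwise equivalence
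$$|\xi|^p-|\eta|^p-p|\eta|^{p-2}\eta\cdot(\xi-\eta)\ \asymp_p\ (|\xi|+|\eta|)^{p-2}|\xi-\eta|^2 .$$
This is proved in the same way as (1.5).

For $p\ge2$ the right side is at least $|\xi-\eta|^p$, which gives (1.2). For $p<2$, Hölder's inequality gives
$$\|\nabla u-\nabla v\|_p^2\le\big\||\nabla u|+|\nabla v|\big\|_p^{2-p}\int(|\nabla u|+|\nabla v|)^{p-2}|\nabla u-\nabla v|^2d\mu .$$
Since $\|\nabla v\|_p\le\|\nabla u\|_p$ for $v\in\mathcal M_u$, (1.2) follows again.

*Optimality.* We use two kinds of perturbation, as in [FZ]. Let $v=U(|x|)$, and fix a closed ball $O\subset\Sigma\setminus\{0\}$.

Near $(1,1,0)$, the map $(s,\lambda,z)\mapsto\nabla[sU_\lambda(|x-z|)]$, with $z\in L$, is Lipschitz into $L^p(\mu)$. As a map into $L^p(O,\mu)$ it is a smooth immersion, because its partial derivatives are linearly independent and real analytic off the origin. Hence every extremal $\tilde v$ close to $v$ satisfies
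$$\|\nabla(v-\tilde v)\|_p\le C'\|\nabla(v-\tilde v)\|_{L^p(O,\mu)} .$$
If $\varphi$ vanishes on $O$, the right side is at most $C'\|\nabla(v+\varphi-\tilde v)\|_p$. So when $\|\nabla\varphi\|_p$ is small, the gradient distance from $v+\varphi$ to the extremals is at least $c'\|\nabla\varphi\|_p$.

Fix a nonzero $\psi\ge0$ in $C_c^\infty(\Sigma\setminus(O\cup\{0\}))$.

- For $\varphi=t\psi$, the deficit is $C^2$ in $t$ near $0$ and is minimal at $0$. Hence it is $O(t^2)$.
- For $\varphi=tk^{D/p_*}\psi(kx)$ with $t>0$, we have $\|v+\varphi\|_{p_*}\ge1$. As $k\to\infty$ the support of $\varphi$ shrinks to the origin, so $\|\nabla(v+\varphi)\|_p^p\to S+t^p\|\nabla\psi\|_p^p$. For large $k$ the deficit is therefore $O(t^p)$.

In both cases the distance to the extremals is at least a fixed multiple of $t$. So no exponent below $\max\{2,p\}$ is possible in (1.2). ∎
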